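\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\IP}{\mathit{IP}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\title{Invertible commuting projector Hamiltonians in two dimensions are trivial}
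\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The group of two-dimensional invertible phases of quantum spin systems is conjectured to be
detected by the chiral central charge. We prove the completeness statement that this conjecture
predicts for exactly solvable models. Consider a commuting projector Hamiltonian with
finite-dimensional sites and local topological order. First, in every dimension, its ground state
is invertible by an evolution with tails if and only if it is invertible by a finite-depth circuit,
and this is equivalent to a condition on regions of one bounded size. Second, in dimension two,
an invertible ground state can be cut along any horizontal line by a circuit of depth four.
It follows that the state is prepared from a product state by a finite-depth circuit with ancillas.
Hence zero is the only element of $\pi_0(\IP_2)$, in Kubota's model of Kitaev's $\Omega$-spectrum,
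that has a periodic representative of this kind.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kitaev's program \cite{Kit13} describes the invertible phases of quantum lattice systems as the
homotopy groups of a single spectrum. Kubota \cite{Kub25} has built such a spectrum $\IP$ out of
almost local Hamiltonians and has computed it down to dimension one, where $\pi_0(\IP_1)=0$.
The first unknown group is $\pi_0(\IP_2)$. It is expected to be infinite cyclic, with the $E_8$
state of \cite{Kit06} as a generator and the chiral central charge as a complete invariant.

This expectation has two halves. One has to construct invariants, and one has to show that a state
whose invariants vanish can be disentangled. Commuting projector Hamiltonians are the first test of
the second half. They carry no energy current, so the conjecture predicts that the invertible ones
are all trivial. The earlier work closest to this question is the following.
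\begin{enumerate}
\item Commuting Hamiltonians have no thermal Hall response \cite{Kit06,KS20} and, in the presence
of a $U(1)$ symmetry, no Hall conductance \cite{KF20}. Indices for general two-dimensional
invertible states are constructed in \cite{Sop24,Sop25}. These results show that certain
invariants exist or vanish. They do not produce a disentangler.
\item Two-dimensional quantum cellular automata are products of circuits and shifts
\cite{FH20}; see also \cite{Haa23}. This settles the question for Hamiltonians that are images of
an on-site Hamiltonian under such an automaton.
\item Translation invariant Pauli stabilizer models on qudits of prime dimension are classified in
\cite{Haa21}.
\item Kim and Ranard \cite{KR24} map a state to a string-net by a circuit, assuming the
entanglement bootstrap axioms and the existence of a gapped boundary.
\end{enumerate}
A general commuting projector Hamiltonian has none of the structures used in (2)--(4). Its terms
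may be redundant, there may be no local operator that violates exactly one of them, and no gapped
boundary is given. We prove the predicted statement without these structures.

\subsection{Completeness for commuting projector Hamiltonians}
Throughout the paper the sites are finite-dimensional and bosonic, and the Hamiltonian satisfies
the local topological order condition (LTQO) of Definition~\ref{defn:Hamiltonian}. Let $\omega$ be
its ground state. A finite set $X$ is called \emph{$\ell$-rigid} if the terms of the Hamiltonian
within distance $\ell$ of $X$ force the reduced state on $X$ to be that of $\omega$. LTQO says that
balls are rigid. An annulus in the toric code is not rigid, because it may surround an anyon.

\begin{introthm}\label{thm:main}
Let $\omega$ be the ground state of a commuting projector Hamiltonian on $\bZ^2$ with LTQO.
The following are equivalent.
\begin{enumerate}
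\item The state $\omega$ is invertible (Definition~\ref{defn:invertible}).
\item For some $\ell\geq 2$, every set of diameter at most $64\ell$ is $\ell$-rigid.
\item After stacking with a product state, $\omega$ is prepared by a finite-depth circuit.
\end{enumerate}
In particular, a periodic commuting projector Hamiltonian with LTQO that is invertible in the sense
of \cite{Kub25} represents zero in $\pi_0(\IP_2)$.
\end{introthm}

Thus \emph{no} nontrivial two-dimensional invertible phase has a periodic commuting projector model
with LTQO. This covers any phase that the known invariants might miss. In (1) the inverse state is
arbitrary, and the evolution that cancels it against $\omega$ may have tails. The conclusion (3) is
strictly local.

Theorem~\ref{thm:main} is deduced from two results. The first holds in every dimension. For these
models it identifies the two usual meanings of invertibility, namely the existence of an inverse
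and the absence of topological excitations.

\begin{introthm}\label{thm:tails}
Let $\omega$ be the ground state of a commuting projector Hamiltonian on $\bZ^d$ with LTQO.
The following are equivalent.
\begin{enumerate}
\item The state $\omega$ is invertible.
\item For some $\ell\geq 2$, every set of diameter at most $2^{d+4}\ell$ is $\ell$-rigid.
\item There is a state $\chi$ such that $\omega\otimes\chi$ is prepared by a finite-depth circuit.
\end{enumerate}
\end{introthm}

The second result constructs the gapped boundary.

\begin{introthm}\label{thm:cut}
Let $d=2$ and assume the conditions of Theorem~\ref{thm:tails}. There is a constant $\ell$ with the
following property. For every horizontal line between two rows of sites there is a circuit $\gamma$
of depth four, without ancillas, such that $\omega\circ\gamma$ is the tensor product of a state
above the line and a state below it. The gates have diameter at most $110\ell$ and are supported
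within distance $3\ell$ of the two rows.
\end{introthm}

\subsection{The method}
Three points need care.

\smallskip\noindent\emph{(1) Tails.}
An inverse with tails gives rigidity only up to an error. The error is removed by observing that
the local operators commuting with the Hamiltonian form an algebra, and that a nontrivial
projection is at distance $1/2$ from the scalars. The local algebras are essentially the logical
algebras of \cite{Haa16}. Exact rigidity then allows us to repair violated terms region by region.
Assembling a short-range entangled state cell by cell is an idea that goes back to \cite{Kit13}.

\smallskip\noindent\emph{(2) The boundary.}
We delete the terms that cross a line and study the operators that commute with the remaining
terms. This is a two-sided version of the boundary algebra of \cite{JNPW23}. We then fix minimal
projections on consecutive intervals, in the manner of \cite{BV05,FH20,Haa23}. In our setting the
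algebra need not be locally generated or have trivial local centers. A minimal projection on an
interval could then entangle the two ends of the interval, and the resulting boundary would not
be local.

\smallskip\noindent\emph{(3) Slicing.}
The main new ingredient is Proposition~\ref{prp:slice}, which removes this difficulty. We attach to
an interval the operators supported in the \emph{infinite vertical strip} over it. These algebras
are still finite-dimensional. They are also closed under cutting an operator into its left and
right halves, because the cut enlarges supports only in the vertical direction.

\subsection{What remains open}
We do not determine $\pi_0(\IP_2)$. By Theorem~\ref{thm:main}, the conjectured completeness of the
chiral central charge would follow if every invertible phase of zero charge contained a commuting
projector model with LTQO and finite-dimensional sites. We do not prove this. Exact commutativity
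is essential to our argument, and fermions are not treated. The analogue of Theorem~\ref{thm:main}
is not expected in dimension three, in view of the three-fermion Walker--Wang model \cite{HFH23}.

\subsection{Organization of the paper}
Section~\ref{sec:setup} fixes the setting. Section~\ref{sec:tails} proves Theorem~\ref{thm:tails}.
Section~\ref{sec:slit} studies the algebra of a slit, and Section~\ref{sec:cut} uses it to prove
Theorem~\ref{thm:cut}. Section~\ref{sec:main} completes the proof of Theorem~\ref{thm:main}.

\subsection*{Notation}
\begin{itemize}
\item Distances in $\bZ^d$ are taken in the supremum norm. We write $B_r(x)$ for the closed ball
and $X^r$ for the closed $r$-neighborhood of $X$. Intervals are intervals of integers.
\item For $*$-subalgebras $M$ and $M'$, we write $M\vee M'$ for the $*$-algebra they generate.
\item A nonzero projection $p$ in a finite-dimensional C*-algebra $M$ is minimal if $pMp=\bC p$.
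Two minimal projections with nonzero product lie in the same simple summand, and so are unitarily
equivalent. Unitaries and minimal projections lift along surjections of finite-dimensional
C*-algebras.
\item We set $\Ad(u)(a)=uau^*$.
\end{itemize}

\section{Commuting projector Hamiltonians}\label{sec:setup}

\subsection{Spin systems and constraints}
A \emph{spin system} on $\bZ^d$ is the C*-algebra $\cA=\bigotimes_x M_{n_x}(\bC)$, where the $n_x$
are finite but not necessarily bounded. We write $\cA_X$ for the subalgebra over $X$ and $\Pi_X$
for the trace-preserving conditional expectation onto it. An operator is \emph{local} if its
support is finite. A \emph{product state} is a tensor product of pure states of the sites.

A \emph{layer} is the automorphism given by a family of unitaries, the gates, whose supports are
disjoint and of uniformly bounded diameter. A \emph{circuit} of depth $k$ is a composition of $k$
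layers. A state is \emph{prepared by a circuit} if its composition with some circuit is a product
state.

\begin{defn}\label{defn:Hamiltonian}
A \emph{commuting projector Hamiltonian} $H=\sum_x(1-P_x)$ is given by mutually commuting
projections $P_x\in\cA_{B_1(x)}$, called the constraints. For finite $Y$ put
$P_Y=\prod_{y\in Y}P_y$. A state $\sigma$ \emph{satisfies} a set $T\subset\bZ^d$ if $\sigma(P_y)=1$
for all $y\in T$.

We say that $H$ has \emph{LTQO}, with ground state $\omega$, if $\omega$ satisfies $\bZ^d$ and
there is a polynomial $\varrho(r)\geq r$ such that, for all $x$ and $r$, every state satisfying
$B_{\varrho(r)}(x)$ agrees with $\omega$ on $\cA_{B_r(x)}$.
\end{defn}

Any finite range reduces to range one by blocking sites. The usual condition of \cite{BHM10}
corresponds to a linear function $\varrho$. Under LTQO, $\omega$ is the only state that satisfies
$\bZ^d$. The states satisfying $\bZ^d$ form a face of the state space, so $\omega$ is pure. We call
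$H$ \emph{periodic} if it is invariant under a finite-index subgroup of the translations.

\begin{defn}
A finite set $X$ is \emph{$\ell$-rigid} if every state satisfying $X^\ell$ agrees with $\omega$ on
$\cA_X$. Equivalently, $P_{X^\ell}\,a\,P_{X^\ell}=\omega(a)P_{X^\ell}$ for all $a\in\cA_X$.
\end{defn}

\subsection{Pinching}
The maps $E_y(a)=P_yaP_y+(1-P_y)a(1-P_y)$ commute with each other. For $T\subset\bZ^d$ and a local
operator $a$, put $E_T(a)=\bigl(\prod_{y\in T}E_y\bigr)(a)$. Only the finitely many $y$ with
$[P_y,a]\neq0$ act nontrivially. The following properties are immediate.
\begin{enumerate}
\item[(E1)] $E_T(a)$ commutes with $P_y$ for $y\in T$, and with every constraint that commutes with
$a$. It is supported in the union of $\supp a$ and the balls $B_1(y)$ with $y\in T$ and
$[P_y,a]\neq0$. In particular it is supported in $(\supp a)^2$.
\item[(E2)] $P_YaP_Y=E_T(a)P_Y$ for every finite $Y$ with $T\cap(\supp a)^1\subset Y\subset T$.
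\item[(E3)] $E_T(ab)=E_T(a)E_T(b)$ if the supports of $a$ and $b$ are at distance more than $4$.
\end{enumerate}

\subsection{Invertibility}
\begin{defn}\label{defn:invertible}
An automorphism $\alpha$ of a spin system is \emph{quasi-local of order $\nu\geq0$} if there is a
function $F(r)$, decaying faster than any power of $r$, such that
\begin{equation}\label{eqn:quasilocal}
\|\alpha^{\pm1}(a)-\Pi_{X^r}\alpha^{\pm1}(a)\|\leq F(r)\,m(X)\,\|a\|,\qquad
m(X)\coloneqq\sum_{x\in X}(1+|x|)^\nu,
\end{equation}
for all finite $X$ and all $a$ supported in $X$. The ground state $\omega$ of $H$ is
\emph{invertible} if there are a state $\check\omega$ of another spin system on $\bZ^d$, a product
state $\omega_0$ and a quasi-local automorphism $\alpha$ with
$(\omega\otimes\check\omega)\circ\alpha=\omega_0$. Here we require that $\nu=0$ or that $H$ is
periodic.
\end{defn}

Circuits are quasi-local of order zero, and so are finite-time evolutions by uniformly almost local
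Hamiltonians on $\bZ^d$. The order $\nu$ is included to accommodate the lattices of \cite{Kub25},
which may extend into auxiliary directions.

\begin{lem}\label{lem:Kubota}
If $H$ is periodic, has LTQO and is invertible in the sense of \cite[\S3.3]{Kub25}, then $\omega$
is invertible in the sense of Definition~\ref{defn:invertible}.
\end{lem}
\begin{proof}
By assumption, $H$ stacked with another gapped Hamiltonian is joined to the trivial Hamiltonian by
a smooth gapped path on a lattice $\Lambda\subset\bR^{d+l}$. The number of points of $\Lambda$ over
the unit cube at $x\in\bZ^d$ is at most $C(1+|x|)^\nu$ for some $C$ and $\nu$. We use two results
of \cite[\S2.3]{Kub25}. The automorphic equivalence theorem gives a locally generated automorphism
$\alpha$ with $(\omega\otimes\check\omega)\circ\alpha=\omega_0$. The Lieb--Robinson bound says
that, for $a$ supported in a finite set $X\subset\Lambda$, the operators $\alpha^{\pm1}(a)$ are
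within $F(r)\cdot\#X\cdot\|a\|$ of their conditional expectations onto the $r$-neighborhood of $X$,
where $F$ decays faster than any power. Merging the points over each unit cube into one site gives
\eqref{eqn:quasilocal}, with another $F$.
\end{proof}

\section{Removing the tails}\label{sec:tails}
In this section $d$ is arbitrary, and $H$ has LTQO with ground state $\omega$.

\subsection{Invertibility implies exact rigidity}
\begin{prp}\label{prp:rigid}
If $\omega$ is invertible, then for every $K$ there is $\ell\geq2$ such that every set of diameter
at most $K\ell$ is $\ell$-rigid.
\end{prp}
\begin{proof}
Let $r$ be large and put $\ell=\varrho(r)+r+2$. Let $X$ have diameter at most $K\ell$, and put
$W=X^2$. If $H$ is periodic, we may translate $X$ to within a bounded distance of the origin. In
either case of Definition~\ref{defn:invertible}, $m(W^r)$ is then bounded by a polynomial in $r$
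that does not depend on $X$. Hence $\eta\coloneqq F(r)\,m(W^r)$ tends to $0$ as $r\to\infty$,
uniformly in $X$.

Let $\sigma$ satisfy $X^\ell$, and put $\sigma'=(\sigma\otimes\check\omega)\circ\alpha$. Let $e_x$
be the rank-one projection at the site $x$ with $\omega_0(e_x)=1$. For $x\in W^r$ we have
$B_{\varrho(r)}(x)\subset X^\ell$. So $\sigma\otimes\check\omega$ and $\omega\otimes\check\omega$
agree on $B_r(x)$, and \eqref{eqn:quasilocal} gives
\[
\sigma'(1-e_x)\leq 2F(r)(1+|x|)^\nu .
\]
Therefore $\sigma'\bigl(\prod_{x\in W^r}e_x\bigr)\geq1-2\eta$. The restrictions of $\sigma'$ and
$\omega_0$ to $W^r$ thus differ in norm by at most $2\sqrt{2\eta}$. Applying
\eqref{eqn:quasilocal} to $\alpha^{-1}$, we obtain
\begin{equation}\label{eqn:approx}
|\sigma(a)-\omega(a)|=|(\sigma'-\omega_0)(\alpha^{-1}(a))|
\leq\bigl(2\eta+2\sqrt{2\eta}\bigr)\|a\|,\qquad a\in\cA_W .
\end{equation}
Fix $r$ so that $2\eta+2\sqrt{2\eta}<1/2$ for all $X$.

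Let $\cS\subset\cA_W$ be the algebra of operators that commute with all constraints, and put
$P=P_{X^\ell}$. The map $s\mapsto sP$ is a $*$-homomorphism on $\cS$. Suppose that its image is
larger than $\bC P$. Then there is a projection $e\in\cS$ with $eP\neq0$ and $(1-e)P\neq0$. States
supported on these two projections satisfy $X^\ell$ and take the values $1$ and $0$ on $e$. This
contradicts \eqref{eqn:approx}. Hence $\cS P=\bC P$.

For $a\in\cA_X$ we have $E_{\bZ^d}(a)\in\cS$ by (E1), and $PaP=E_{\bZ^d}(a)P$. So $PaP$ is a
multiple of $P$. Evaluating in $\omega$ shows that the multiple is $\omega(a)$.
\end{proof}

\subsection{Local repair}
For $T\subset\bZ^d$ put $T^\circ=\{y: B_{2\ell}(y)\subset T\}$.

\begin{lem}\label{lem:repair}
Let $O$ be a finite set such that every subset of $O^1$ is $\ell$-rigid, and let $T\subset\bZ^d$.
There are operators $V_0,\dots,V_n\in\cA_{O^1}$ with $\sum_jV_j^*V_j=1$ and the following
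properties.
\begin{enumerate}
\item Each $V_j$ commutes with $P_y$ for all $y\in T^\circ\setminus O$.
\item If $\sigma$ satisfies $T$, then the state $a\mapsto\sum_j\sigma(V_j^*aV_j)$ satisfies $O$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cS$ be the algebra of operators in $\cA_{O^1}$ that commute with $P_y$ for all
$y\in T^\circ\setminus O$. It contains $P_O$. Let $z$ be the central support of $P_O$ in $\cS$.

Put $W=O^1\cap(T^\circ\setminus O)^1$. The algebra $\cS$ contains $\cA_{O^1\setminus W}$, so its
center lies in $\cA_W$. In particular $z\in\cA_W$. The set $W$ is $\ell$-rigid and
$W^\ell\subset T$. Hence every state $\sigma$ satisfying $T$ has
\[
\sigma(z)=\omega(z)\geq\omega(P_O)=1 .
\]
By the definition of the central support, there are partial isometries $V_1,\dots,V_n\in\cS$ with
$P_OV_j=V_j$ and $\sum_{j\geq1}V_j^*V_j=z$. Put $V_0=1-z$. Then (1) holds, and
$\sum_jV_j^*P_OV_j\geq z$ gives (2).
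\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tails}]
The implication (1)$\Rightarrow$(2) is Proposition~\ref{prp:rigid}. The implication
(3)$\Rightarrow$(1) holds because circuits are quasi-local of order zero. Assume (2).

Put $s=2^{d+1}\ell$. Tile $\bZ^d$ by the cubes $C_v=4sv+[0,4s)^d$, $v\in\bZ^d$, and color $C_v$ by
$v\bmod2$. Number the colors $1,\dots,2^d$. Let $O_v=C_v^{\,s}$. The sets $O_v^1$ have diameter at
most $6s+2\leq2^{d+4}\ell$, and those of one color are disjoint.

Start from any product state, and put $T_0=\emptyset$. Suppose that the state after $k-1$ steps
satisfies $T_{k-1}$. In step $k$, apply the channels of Lemma~\ref{lem:repair}, with $T=T_{k-1}$,
to all sets $O_v$ of color $k$. Their supports are disjoint, so the new state satisfies
\[
T_k\coloneqq T_{k-1}^\circ\cup\bigcup_{v\text{ of color }k}O_v .
\]
By induction, $T_k$ contains the $(s-2\ell(k-1))$-neighborhood of every cube of color at most $k$.
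Hence $T_{2^d}=\bZ^d$, and the final state is $\omega$.

Each channel is implemented by a unitary on $\cA_{O_v^1}$ and a finite-dimensional ancilla in a
pure state. We obtain a state, prepared by a circuit of depth $2^d$, whose restriction to $\cA$ is
$\omega$. Since $\omega$ is pure, this state has the form $\omega\otimes\chi$.
\end{proof}

\section{The algebra of a slit}\label{sec:slit}
From now on $d=2$, and $\omega$ satisfies the conditions of Theorem~\ref{thm:tails}.

\subsection{Erasing part of an operator}
Let $\chi$ be as in Theorem~\ref{thm:tails}(3), and let $\tA$ be the spin system on which
$\omega\otimes\chi$ is defined. Let $\beta$ be a circuit such that
$(\omega\otimes\chi)\circ\beta$ is a product state. The algebras $\cB_X=\beta(\tA_X)$ form a second
tensor factorization of $\tA$, for which $\omega\otimes\chi$ is a product state. Let
$e_x\in\cB_{\{x\}}$ be the minimal projection with $(\omega\otimes\chi)(e_x)=1$.

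Let $\sE=\mathrm{id}\otimes\chi\colon\tA\to\cA$. This is an $\cA$-bimodule map that does not
enlarge supports. We now choose the constant $\ell\geq2$ anew, so large that for all $X$ and $x$
\begin{equation}\label{eqn:ell}
\cB_X\subset\tA_{X^\ell},\qquad \tA_X\subset\cB_{X^\ell},\qquad
P_{B_\ell(x)}\,\sE(1-e_x)\,P_{B_\ell(x)}=0 .
\end{equation}
The last condition can be met by LTQO, because $\sE(1-e_x)$ is supported within a bounded distance
of $x$ and has expectation $0$ in $\omega$. By \eqref{eqn:ell}, the states $\omega$ and $\chi$ and
the map $\sE$ are multiplicative on operators whose supports are at distance more than $2\ell$.

For $Z\subset\bZ^2$, let $\Gamma_Z\colon\tA\to\cB_{Z^c}$ be the map that evaluates the tensor
factor $\cB_Z$ in the state $\omega\otimes\chi$. It is a $\cB_{Z^c}$-bimodule map.

\begin{lem}\label{lem:erase}
Let $a\in\cA_X$ with $X$ finite. Then $\Gamma_Z(a)\in\cB_{X^\ell\setminus Z}$, and
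\[
P_Y\,a\,P_Y=P_Y\,\sE(\Gamma_Z(a))\,P_Y
\]
for every finite set $Y$ containing $(Z\cap X^\ell)^\ell$.
\end{lem}
\begin{proof}
The first claim follows from $a\in\cB_{X^\ell}$. Let $e$ be the product of the $e_x$ over
$x\in Z\cap X^\ell$. Then $eae=\Gamma_Z(a)e$. Represent $\cA$ faithfully and the ancillas in the
GNS representation of $\chi$, and put $V\xi=\xi\otimes\Omega_\chi$. Then $\sE(b)=V^*bV$. By
\eqref{eqn:ell}, $(1-e_x)VP_Y=0$ for each $x\in Z\cap X^\ell$, so $eVP_Y=VP_Y$. Hence
\[
P_YaP_Y=P_YV^*\,eae\,VP_Y=P_YV^*\,\Gamma_Z(a)\,VP_Y. \qedhere
\]
\end{proof}

\subsection{Definition and finite dimensionality}
We treat the line $x_2=\frac12$. All constants will be independent of this choice. Put
\[
S=\bZ\times\{0,1\},\qquad T=\bZ^2\setminus S .
\]
Each constraint in $T$ is supported either in the upper half-plane $\{x_2\geq1\}$ or in the lower
half-plane $\{x_2\leq0\}$. We think of $S$ as a slit along which the constraints have been removed.

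\begin{defn}
Let $\cN$ be the $*$-algebra of local operators of $\cA$ that commute with $P_y$ for all $y\in T$.
Let $\cI\subset\cN$ be the $*$-ideal of those $a$ with $aP_Y=0$ for some finite $Y\subset T$, and
put $N=\cN/\cI$. For a finite interval $I$, let $N(I)\subset N$ be the image of the elements of
$\cN$ supported in $I\times\bZ$. Let $N^+(I)$ and $N^-(I)$ be the images of those that are
moreover supported in the upper and in the lower half-plane.
\end{defn}

The algebras $N(I)$ and $N(I')$ commute if $I\cap I'=\emptyset$. Since each constraint in $T$ acts
on one side of the line, $\cN$ is the algebraic tensor product of its upper and lower parts.
Therefore
\begin{equation}\label{eqn:twosides}
N(I)=N^+(I)\vee N^-(I),\qquad [N^+(I),N^-(I)]=0 .
\end{equation}
A state satisfying $T$ vanishes on $\cI$, and so defines a state of $N$. All constraints belong to
$\cN$, and we use the same letters for their images in $N$.

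\begin{lem}\label{lem:finite}
Every element of $N(I)$ has a representative in $\cN$ supported in $(I\times\{0,1\})^{3\ell}$.
In particular, $N(I)$ is a finite-dimensional C*-algebra. Every unitary of $N(I)$ has a unitary
representative with this support.
\end{lem}
\begin{proof}
Let $a\in\cN$ be supported in $I\times\bZ$, and let $Z$ be the complement of $S^\ell$. Then
$Z^\ell\subset T$. By Lemma~\ref{lem:erase} and \eqref{eqn:ell}, the operator $\sE(\Gamma_Z(a))$ is
supported in $(I\times\{0,1\})^{2\ell}$. So $a'=E_T(\sE(\Gamma_Z(a)))$ lies in $\cN$ and has the
required support. For a large finite $Y\subset T$, Lemma~\ref{lem:erase} and (E2) give
$aP_Y=P_YaP_Y=a'P_Y$. Hence $a-a'\in\cI$.

Thus $N(I)$ is a $*$-subalgebra of a quotient of a finite-dimensional C*-algebra. For the last
claim, write the unitary as $e^{ib}$ with $b$ self-adjoint, and exponentiate a self-adjoint
representative of $b$.
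\end{proof}

\subsection{Slicing}
For $i\in\bZ$ put $m_i=100\ell i$, and define the intervals
\begin{gather*}
J_i=[m_i-50\ell,\,m_i+50\ell),\qquad
J_i^L=[m_i-50\ell,\,m_i-2\ell],\qquad
J_i^R=[m_i+2\ell,\,m_i+50\ell),\\
K_i=J_i^R\cup J_{i+1}^L=[m_i+2\ell,\,m_{i+1}-2\ell].
\end{gather*}
We close the slit near each point $m_i$. Put
\[
T_i=[m_i-10\ell,\,m_i+10\ell]\times\{0,1\},\qquad h_i=P_{T_i}\in N(J_i),\qquad
T'=T\cup\bigcup_iT_i .
\]
For an interval $I$, let $D(I)\subset N(I)$ be the image of the local operators supported in
$I\times\bZ$ that commute with $P_y$ for all $y\in T'$. The algebras $D(I)$ commute with every
$h_j$.

\begin{prp}\label{prp:slice}
The following identities hold in $N$, where $h=h_ih_{i+1}$ in the second one.
\begin{align}
h_i\,N(J_i)\,h_i&=h_i\,\bigl(D(J_i^L)\vee D(J_i^R)\bigr),\label{eqn:slice1}\\
h\,N(J_i\cup J_{i+1})\,h&=h\,\bigl(D(J_i^L)\vee D(K_i)\vee D(J_{i+1}^R)\bigr).\label{eqn:slice2}
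\end{align}
\end{prp}

The important feature is that the right-hand sides involve no operator supported outside the
vertical strip used on the left.

\begin{proof}
The inclusions $\supset$ are clear. We prove the other inclusions together. Let $j=i$ for
\eqref{eqn:slice1} and $j=i+1$ for \eqref{eqn:slice2}, and put $I=J_i\cup J_j$. Let $a\in\cN$ be
supported in $I\times\bZ$. Put
\[
Z=\{x: |x_1-m_i|\leq5\ell\ \text{ or }\ |x_1-m_j|\leq5\ell\}.
\]
Then $Z^\ell\subset T\cup T_i\cup T_j$. The complement of $Z$ is the union of
\[
X_L=\{x_1<m_i-5\ell\},\qquad X_M=\{m_i+5\ell<x_1<m_j-5\ell\},\qquad X_R=\{x_1>m_j+5\ell\},
\]
where $X_M$ is empty if $j=i$. So $\Gamma_Z(a)$ is a local element of
$\cB_{X_L}\otimes\cB_{X_M}\otimes\cB_{X_R}$.

Let $\cG_L$ be the set consisting of all local operators of $\cA$ supported to the left of
$I\times\bZ$, together with the constraints $P_y$ with $y\in T$ and $y_1\leq m_i-7\ell$. Define
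$\cG_R$ in the same way on the right. By \eqref{eqn:ell}, $\cG_L\subset\cB_{X_L}$ and
$\cG_R\subset\cB_{X_R}$. Both sets commute with $a$. By the bimodule property they commute with
$\Gamma_Z(a)$. We can therefore write a finite sum
\[
\Gamma_Z(a)=\sum_k b_k^L\,b_k^M\,b_k^R
\]
of local operators $b_k^\bullet\in\cB_{X_\bullet}$, where $b_k^L$ commutes with $\cG_L$ and $b_k^R$
commutes with $\cG_R$. We take $b_k^M=1$ if $j=i$. Put
\[
a_k^\bullet=E_{T'}\bigl(\sE(b_k^\bullet)\bigr),\qquad \bullet=L,M,R .
\]

We locate these operators. The operator $\sE(b_k^L)$ commutes with $\cG_L$. Together with
\eqref{eqn:ell}, this shows that it is supported in $\{m_i-50\ell\leq x_1<m_i-4\ell\}$. It also
shows that a constraint $y\in T'$ that fails to commute with it has
$m_i-10\ell\leq y_1\leq m_i-4\ell$. By (E1), $a_k^L$ is supported in $J_i^L\times\bZ$, and its
class lies in $D(J_i^L)$. Symmetrically, the class of $a_k^R$ lies in $D(J_j^R)$. If $j=i+1$, then
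$\sE(b_k^M)$ is supported in $\{m_i+4\ell<x_1<m_j-4\ell\}$, so the class of $a_k^M$ lies in
$D(K_i)$.

For each $k$, the supports of the three operators $b_k^\bullet$ are at mutual distance at least
$8\ell$. So $\sE$ and $E_{T'}$ are multiplicative on their product. Let $Y$ be a large finite set
with $T_i\cup T_j\subset Y\subset T\cup T_i\cup T_j$. Lemma~\ref{lem:erase}, (E2) and (E3) give
\[
P_Y\,a\,P_Y=\sum_k a_k^L\,a_k^M\,a_k^R\,P_Y .
\]
Since $P_Y=h_ih_jP_{Y\cap T}$, this is the required identity modulo $\cI$.
\end{proof}

We also need the vacuum projection between two consecutive points $m_i$. Put
\[
\epsilon_i=P_{(m_i+10\ell,\;m_{i+1}-10\ell)\times\{0,1\}}\in D(K_i).
\]

\begin{lem}\label{lem:vacuum}
With $h=h_ih_{i+1}$, the projection $\epsilon_ih$ is minimal in the algebra $D(K_i)h$.
\end{lem}
\begin{proof}
It is nonzero because $\omega(\epsilon_ih)=1$. Let $a$ represent an element of $D(K_i)$, with
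finite support $X\subset K_i\times\bZ$. Apply Lemma~\ref{lem:erase} with $Z=X^\ell$, so that
$\Gamma_Z(a)=\omega(a)1$. The set $X^{2\ell}$ lies in $[m_i,m_{i+1}]\times\bZ$. Every constraint in
it belongs to $T$ or is a factor of $\epsilon_ih$. Hence
$\epsilon_ih\,a\,\epsilon_ih=\omega(a)\epsilon_ih$ in $N$.
\end{proof}

\section{Cutting along a line}\label{sec:cut}
We construct projections, each supported on one side of the line, that together with the
constraints in $T$ determine a unique state. We also show that a circuit carries this state to
$\omega$. All computations take place in $N$. We repeatedly use that $\omega(h_i)=1$, and that
$\omega$ is multiplicative on elements of $D(K_i)$ for different $i$. The latter holds because the
intervals $K_i$ are at mutual distance at least $4\ell$.

\subsection{Projections on the intervals}
The algebras $D(J_i^R)$ and $D(J_{i+1}^L)$ are commuting subalgebras of $D(K_i)$. Decompose their
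units into minimal projections. We can then choose, for every $i$, minimal projections
$f_i^R\in D(J_i^R)$ and $f_{i+1}^L\in D(J_{i+1}^L)$ such that
\[
c_i\coloneqq f_i^Rf_{i+1}^L\in D(K_i)\quad\text{satisfies}\quad\omega(c_i)>0 .
\]
Put $f_i=h_if_i^Lf_i^R\in N(J_i)$.

\begin{lem}\label{lem:intervals}
The projection $f_i$ is minimal in $N(J_i)$. There are projections $q_i^\pm\in N^\pm(J_i)$ and a
unitary $v_i\in N(J_i)$ with $v_if_iv_i^*=q_i^+q_i^-$.
\end{lem}
\begin{proof}
We have $\omega(f_i)=\omega(f_i^L)\omega(f_i^R)>0$, so $f_i\neq0$. By \eqref{eqn:slice1},
$f_iN(J_i)f_i=\bC f_i$. By \eqref{eqn:twosides}, the unit of $N(J_i)$ is a sum of products $q^+q^-$
of minimal projections $q^\pm\in N^\pm(J_i)$. Each such product is zero or minimal in $N(J_i)$.
One of them has nonzero product with $f_i$, and so is unitarily equivalent to $f_i$.
\end{proof}

\subsection{Projections at the junctions}
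Let $G_i^\pm$ be the commutant of $N^\pm(J_i)\vee N^\pm(J_{i+1})$ in $N^\pm(J_i\cup J_{i+1})$, and
put $G_i=G_i^+\vee G_i^-$. This algebra commutes with $N(J_j)$ for every $j$.

\begin{lem}\label{lem:junctions}
There are projections $r_i^\pm\in G_i^\pm$, a projection $p_i\leq c_i$ in $D(K_i)$ and a unitary
$u_i\in D(K_i)$ such that
\begin{align}
r_i^+r_i^-\,f_if_{i+1}&=p_i\,f_if_{i+1},\label{eqn:rp}\\
u_i\epsilon_iu_i^*\,h_ih_{i+1}&=p_i\,h_ih_{i+1}.\label{eqn:up}
\end{align}
\end{lem}
\begin{proof}
Write $M=N(J_i)\vee N(J_{i+1})$, $A=N(J_i\cup J_{i+1})$ and $h=h_ih_{i+1}$. Put
\[
f=f_if_{i+1}=h\,f_i^L\,c_i\,f_{i+1}^R .
\]
Then $\omega(f)=\omega(f_i^L)\,\omega(c_i)\,\omega(f_{i+1}^R)>0$, and $f$ is minimal in $M$. We
describe the corner $fAf$ in two ways.

First, $G_i$ is the whole commutant of $M$ in $A$. Indeed, average over the unitary groups of
$N^+(J_i)\vee N^+(J_{i+1})$ and of $N^-(J_i)\vee N^-(J_{i+1})$. This fixes every element that
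commutes with $M$. By \eqref{eqn:twosides}, it maps $A$ into $G_i$.

Choose partial isometries $w_1=f,w_2,\dots,w_n\in M$ with $w_k^*w_k=f$, whose range projections are
orthogonal and add up to the central support of $f$ in $M$. For $a\in fAf$, the element
$\hat a=\sum_kw_kaw_k^*$ commutes with $M$ and satisfies $\hat af=a$. Hence
\begin{equation}\label{eqn:corner1}
fAf=G_if .
\end{equation}

Second, by \eqref{eqn:slice2} and the minimality of $f_i^L$ and $f_{i+1}^R$, the map
\begin{equation}\label{eqn:corner2}
c_iD(K_i)c_i\longrightarrow fAf,\qquad a\longmapsto af,
\end{equation}
is a surjective $*$-homomorphism.

Since $\omega(f)>0$, we can choose minimal projections $r_i^\pm\in G_i^\pm$ with
$\omega(r_i^+r_i^-f)>0$. The product $r_i^+r_i^-$ is minimal in $G_i$. By \eqref{eqn:corner1},
$r_i^+r_i^-f$ is minimal in $fAf$. Lift it through \eqref{eqn:corner2} to a minimal projection
$p_i\leq c_i$ of $D(K_i)$. This gives \eqref{eqn:rp}.

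Now $\omega(p_i)\geq\omega(p_if)>0$. So $p_ih$ is a minimal projection of $D(K_i)h$. So is
$\epsilon_ih$, by Lemma~\ref{lem:vacuum}. Their product is nonzero, because
$\omega(\epsilon_ih\,p_i)=\omega(p_i)>0$. Hence they are conjugate by a unitary of $D(K_i)h$.
Lifting this unitary to $u_i\in D(K_i)$ gives \eqref{eqn:up}.
\end{proof}

\subsection{The circuit}
\begin{proof}[Proof of Theorem~\ref{thm:cut}]
By Lemma~\ref{lem:finite}, $u_i$ and $v_i$ have unitary representatives in $\cN$, supported in
$(K_i\times\{0,1\})^{3\ell}$ and $(J_i\times\{0,1\})^{3\ell}$ respectively. Within each of the two
families, the supports for indices of equal parity are disjoint. Applying the even gates and then
the odd gates defines circuits $\theta_u$ and $\theta_v$ of depth two.

Both circuits fix the constraints in $T$, and so induce automorphisms of $N$. In $N$ the $u_i$
commute with each other, and so do the $v_i$. The induced automorphisms are therefore
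$\prod_i\Ad(u_i)$ and $\prod_i\Ad(v_i)$. By Lemmas~\ref{lem:intervals} and~\ref{lem:junctions},
\begin{equation}\label{eqn:action}
\theta_u(\epsilon_ih_ih_{i+1})=p_ih_ih_{i+1},\qquad
\theta_v(f_i)=q_i^+q_i^-,\qquad \theta_v(r_i^\pm)=r_i^\pm .
\end{equation}

For a state $\sigma$ of $\cA$ that satisfies $T$, consider the following conditions, each imposed
for all $i$.
\begin{enumerate}
\item[(a)] $\sigma(h_i)=\sigma(\epsilon_i)=1$.
\item[(b)] $\sigma(h_i)=\sigma(p_i)=1$.
\item[(c)] $\sigma(f_i)=\sigma(r_i^+)=\sigma(r_i^-)=1$.
\item[(d)] $\sigma(q_i^+)=\sigma(q_i^-)=\sigma(r_i^+)=\sigma(r_i^-)=1$.
\end{enumerate}
Condition (a) says that $\sigma$ satisfies every constraint, that is, $\sigma=\omega$. By
\eqref{eqn:action}, $\sigma$ obeys (b) if and only if $\sigma\circ\theta_u$ obeys (a). Likewise,
$\sigma$ obeys (d) if and only if $\sigma\circ\theta_v$ obeys (c).

Conditions (b) and (c) are equivalent. If (b) holds, then $p_i\leq c_i$ gives
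$\sigma(f_i^R)=\sigma(f_{i+1}^L)=1$ for all $i$. Hence $\sigma(f_i)=1$, and \eqref{eqn:rp} gives
$\sigma(r_i^\pm)=1$. If (c) holds, then $f_i\leq h_i$ gives $\sigma(h_i)=1$, and \eqref{eqn:rp}
gives $\sigma(p_i)=1$.

Consequently there is exactly one state that satisfies $T$ and obeys (d), namely
\[
\omega'=\omega\circ\gamma,\qquad \gamma\coloneqq\theta_u^{-1}\circ\theta_v^{-1}.
\]
Let $\omega^+$ and $\omega^-$ be the restrictions of $\omega'$ to the two half-planes. Each
constraint in $T$ is supported in one half-plane, and each of $q_i^\pm$ and $r_i^\pm$ has a
representative supported in one half-plane. So $\omega^+\otimes\omega^-$ also satisfies $T$ and
obeys (d). By uniqueness, $\omega'=\omega^+\otimes\omega^-$.
\end{proof}

\begin{rmk}
Finite dimensionality of the sites enters through Lemma~\ref{lem:finite}, which supplies the
minimal projections. The assumption $d=2$ enters because the slit is a line. The pieces $J_i$ then
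meet only in pairs, and two families of projections are enough to determine a state.
\end{rmk}

\section{Triviality of invertible ground states}\label{sec:main}

\subsection{One-dimensional states}
After cutting along parallel lines we are left with chains. These are handled by the following
standard consequence of the uniqueness of purifications.

\begin{lem}\label{lem:chain}
Let $\cA_L$ and $\cA_R$ be the algebras of two spin systems. Let $\sigma$ be a pure state of
$\cA_L\otimes M_n\otimes\cA_R$ whose restriction to $\cA_L\otimes\cA_R$ is a product
$\sigma_L\otimes\sigma_R$. Then there are finite-dimensional ancillas $M_{n'}$ and $M_{n''}$, in
pure states, and a unitary in $M_{n'}\otimes M_n\otimes M_{n''}$ that turns $\sigma$ into a tensor
product of pure states of $\cA_L\otimes M_{n'}$, of $M_n$, and of $M_{n''}\otimes\cA_R$.
\end{lem}
\begin{proof}
The GNS representation of $\sigma$ has the form $\pi\otimes\mathrm{id}$ on
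$\mathcal H\otimes\bC^n$, where $\pi$ is an irreducible representation of $\cA_L\otimes\cA_R$.
So $\sigma_L\otimes\sigma_R$ is given by a density matrix of finite rank in $\pi$, and the commutant
of its GNS representation is a matrix algebra. This commutant is the tensor product of the GNS
commutants of $\sigma_L$ and $\sigma_R$. Hence both of these are matrix algebras. It follows that
$\sigma_L$ and $\sigma_R$ extend to pure states $\xi_L$ of $\cA_L\otimes M_{n'}$ and $\xi_R$ of
$M_{n''}\otimes\cA_R$, for some $n'$ and $n''$.

We now have two pure extensions of $\sigma_L\otimes\sigma_R$ by the matrix algebra
$M_{n'}\otimes M_n\otimes M_{n''}$. One is $\sigma$ together with pure ancillas. The other is
$\xi_L\otimes\xi_R$ together with a pure state of $M_n$. In both cases the irreducible
representation of $\cA_L\otimes\cA_R$ that occurs is $\pi$. So both are given by vectors in
$\mathcal H\otimes\bC^{n'nn''}$ with the same reduced density matrix on $\mathcal H$. By the
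Schmidt decomposition, they differ by a unitary on the second factor.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The equivalence (1)$\Leftrightarrow$(2) is the case $d=2$ of Theorem~\ref{thm:tails}, and
(3)$\Rightarrow$(1) is clear. Assume (1).

Let $\gamma_k$ be the circuit of Theorem~\ref{thm:cut} for the line $x_2=10\ell k+\frac12$. These
circuits have disjoint supports, so $\gamma=\prod_k\gamma_k$ is a circuit of depth four. The state
$\omega\circ\gamma_k$ is a product across the $k$-th line. Every other $\gamma_{k'}$ acts on one
side of that line. Hence $\omega\circ\gamma$ is a product across every line. It is pure, so it is a
tensor product of pure states of horizontal strips of height $10\ell$.

The state $\omega$ is multiplicative on operators at distance more than $2\ell$, and $\gamma$ is a
circuit. So there is a constant $b$ such that $\omega\circ\gamma$ is multiplicative on operators at
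distance more than $b$. Divide every strip into blocks of width $b+1$. For each block, apply
Lemma~\ref{lem:chain} to the state of its strip, with $M_n$ the algebra of the block. Place the two
ancillas at sites of the block.

The resulting unitaries have disjoint supports and form one layer. The cut made in one block is
preserved by the unitaries of the other blocks, since each of them acts on one side of that cut.
After this layer the state is a tensor product of pure states of two kinds. The first kind lives on
the original sites of one block. The second lives on the right ancilla of one block and the left
ancilla of the next. Each factor is turned into a product state by a single gate, and these gates
can be arranged in at most three layers. This proves (3).

Finally, let $H$ be periodic, with LTQO, and invertible in the sense of \cite{Kub25}. As usual, we
allow internal degrees of freedom of every finite dimension. The GNS Hamiltonian of $H$ is a sum of
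commuting projections. Its kernel is spanned by the ground state vector, because $\omega$ is the
only state that satisfies all constraints and is pure. So $(H,\omega)$ is non-degenerate with gap
one.

By Lemma~\ref{lem:Kubota} and (3), a circuit carries $\omega$, stacked with trivial ancillas, to
the ground state $\omega_0$ of the trivial Hamiltonian $\mathsf h$. Every gate has the form
$e^{iA}$ with $\|A\|\leq\pi$. Turning on the layers one after another therefore gives a smooth path
of gapped finite-range Hamiltonians. It starts at $H$ stacked with the trivial Hamiltonian of the
ancillas, and it ends at a Hamiltonian $H'$ with ground state $\omega_0$.

The gap condition for $(H',\omega_0)$ reads $\omega_0(a^*[H',a])\geq\omega_0(a^*a)$ for all almost
local $a$ with $\omega_0(a)=0$. It is preserved under convex combinations of Hamiltonians. Hence
the segment from $H'$ to $\mathsf h$ is gapped as well, and $[H]=0$ in $\pi_0(\IP_2)$. \qed

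\end{document}
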